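\documentclass[11pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmtwo}{Theorem \ref{thm:two}}
\newtheorem*{thmcomp}{Theorem \ref{thm:comparison}}
\newtheorem*{thmmor}{Theorem \ref{thm:morita}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand\K{\Bbbk}
\newcommand\Z{\mathbb{Z}}
\newcommand\cS{\mathcal{S}}
\DeclareMathOperator{\Kdim}{Kdim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}

\title{Simple noetherian rings and Stafford's two-generator conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

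\begin{document}
\maketitle

\begin{abstract}
Stafford proved in 1978 that every right ideal of a Weyl algebra in characteristic zero has two generators. His conjecture predicts the same for all simple noetherian rings. We prove it for every simple noetherian ring with infinite center and finite Krull dimension. In particular this settles the problem, in characteristic zero, for differential operators on smooth affine varieties and for simple quotients of enveloping algebras of finite-dimensional Lie algebras.

More generally, over such a ring a finitely generated module maps onto every finitely generated module of smaller rank. This gives the exact number of generators of every module, stable rank at most two, and splitting and cancellation above rank one.

Finally, we show that such a ring is Morita equivalent to a domain whenever its global dimension is finite.
\end{abstract}

\tableofcontents

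\section{Preliminaries}
\subsection{Introduction}

Over a commutative noetherian ring, the bounds in the theorems of Forster--Swan, Serre and Bass grow with the dimension of the ring, and this growth is unavoidable. Simple rings behave differently. Over a simple ring which is not artinian, every module of finite length is cyclic, by an argument going back to Eisenbud and Robson \cite{ER}. Stafford extended this in two directions.

\begin{thm*}[\cite{St76}, \cite{St78}]\leavevmode
\begin{enumerate}[{\rm (a)}]
\item In a simple right noetherian ring of Krull dimension $n<\infty$, every right ideal is generated by $n+1$ elements.
\item In the Weyl algebra $A_n(\K)$ over a field of characteristic zero, every right ideal is generated by two elements.
\end{enumerate}
\end{thm*}

The assertion that two generators suffice in every simple noetherian ring is known as \emph{Stafford's conjecture}; see \cite{St78}, \cite{CL}. The proof of (b) uses the coordinates of the Weyl algebra, and it has been adapted to some other rings of differential operators \cite{CL}, \cite{QR}. For the ring $\mathcal D(X)$ of differential operators on an arbitrary smooth affine variety, Coutinho and Holland \cite{CH} obtained three generators. To our knowledge the conjecture has remained open for $\mathcal D(X)$, and for general simple rings no bound independent of the Krull dimension was known, even over $\mathbb C$. The general splitting and cancellation theorems of \cite{St77} also depend on the Krull dimension.

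A related problem, originating with Faith, is to decide which simple noetherian rings are Morita equivalent to domains. Not all of them are \cite{St78b}, but the question has persisted for rings of finite global dimension. The answer is positive in global dimension at most two, by a theorem of Faith and Michler (see \cite{CF}), and for finite global dimension and Krull dimension one \cite{St79}.

In this paper we solve both problems for rings satisfying the following hypothesis, where $\omega$ is the first infinite ordinal:
\begin{equation}\tag{H}\label{H}
\text{the center of $A$ is infinite, and $\Kdim A_A\le\omega$.}
\end{equation}
Every simple noetherian ring of characteristic zero and finite Krull dimension satisfies \eqref{H}. We do not settle either problem for rings with finite center or with Krull dimension greater than $\omega$.

Our argument loosely resembles the proof of local surjectivity for twisted generalized Weyl algebras by Hartwig and Serganova \cite[Thm.~4.18]{HS}. They record the failure of a map to be onto by products of linear factors $u-k$ in commuting variables. When their multiquiver has no cycles, the choices attached to different edges are independent, and the zeros of these products can be avoided. Our proof has two steps: secure independence, then avoid the zeros. We adjoin a central variable $u$ and deform a map $\varphi$ to $\varphi+ux$. The main new step is to produce a direction $x$ independent of $\varphi$ by descending induction on Krull dimension. The theorems of \cite{HS} are used only in Section \ref{sec:tgw}.

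The paper is organized as follows. Section \ref{sec:pencils} treats pencils of homomorphisms. In Section \ref{sec:perturbation} we prove a surjectivity theorem over an arbitrary algebra (Theorem \ref{thm:key}) and a criterion for modules to be cyclic (Theorem \ref{thm:cyclic}). These give our first main result.

\begin{thmtwo}
Let $A$ be a simple right noetherian ring satisfying \eqref{H}. Then every finitely generated torsion right $A$-module is cyclic, and every right ideal of $A$ is generated by two elements.
\end{thmtwo}

In Section \ref{sec:structure} we pass to modules of positive rank. The rank is normalized by $\rk A=1$, and may be fractional if $A$ is not a domain.

\begin{thmcomp}
Let $A$ be a simple noetherian ring satisfying \eqref{H}, and let $F,M$ be finitely generated right $A$-modules with $\rk F>\rk M$. If $\alpha:F\to M$ and $\beta:G\to M$ are homomorphisms with $\alpha(F)+\beta(G)=M$, then $\alpha+\beta\theta$ is surjective for some $\theta:F\to G$. In particular, $M$ is a homomorphic image of $F$.
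\end{thmcomp}

The stable range, splitting and cancellation theorems known for the Weyl algebras follow, with the same bounds (Corollary \ref{cor:structure}). Our last main result shows that the only obstruction in Faith's problem lies in $K_0$.

\begin{thmmor}
Let $A$ be a simple noetherian ring of Goldie rank $s$ satisfying \eqref{H}. The following are equivalent:
\begin{enumerate}[{\rm (i)}]
\item $A$ is Morita equivalent to a domain;
\item $\rk:K_0(A)\to\frac1s\Z$ is surjective;
\item $1\in A$ is a sum of $s$ nonzero orthogonal idempotents.
\end{enumerate}
These conditions hold if $A$ has finite global dimension.
\end{thmmor}

Section \ref{sec:applications} applies the results to differential operators, enveloping algebras and twisted generalized Weyl algebras.

\subsection{Notation}
Throughout, $\K$ is an infinite field and $A$ is a unital $\K$-algebra. When $A$ is simple and satisfies \eqref{H}, we may take $\K$ to be its center. Modules are right modules, and homomorphisms are written on the left. A noetherian ring is one which is noetherian on both sides. If $I$ is a right ideal, $\varphi:I\to N$ is a homomorphism and $x\in N$, then $\varphi+x$ denotes the homomorphism
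\[ I\to N,\qquad a\mapsto\varphi(a)+xa. \]

\subsection{Background on noetherian modules}

\subsubsection{Krull dimension and length}
We write $\Kdim$ for Krull dimension in the sense of Gabriel and Rentschler, with $\Kdim 0=-1$; see \cite[Ch.~6]{MR}. It is defined for every noetherian module $M$, and
\[\Kdim M=\max\{\Kdim M',\Kdim M/M'\}\qquad\text{for } M'\subseteq M.\]
A nonzero module is \emph{critical} if all its proper quotients have smaller Krull dimension. Every nonzero noetherian module has a critical submodule. Hence every noetherian module has a finite series with critical factors.

\begin{lem}\label{lem:length}
Let $d\ge0$ be an integer. There is a function $\ell_d$ from noetherian modules of Krull dimension at most $d$ to $\Z_{\ge0}$ which is additive on short exact sequences, and such that $\ell_d(M)=0$ if and only if $\Kdim M<d$.
\end{lem}
\begin{proof}
Let $\ell_d(M)$ be the number of factors of dimension $d$ in a series with critical factors. In any finite series of a critical module of dimension $d$, exactly one factor has dimension $d$, namely the lowest nonzero one. So the count is unchanged by refinement, and by Schreier's theorem it does not depend on the series. Additivity follows by concatenating series. The last assertion is clear.
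\end{proof}

\subsubsection{Rank}
Let $A$ be simple and right noetherian. Its right Goldie quotient ring $Q$ is simple artinian, and the length $s$ of $Q_Q$ is the \emph{Goldie rank} of $A$. For a finitely generated module $M$ put
\[\rk M=\tfrac1s\operatorname{length}_Q(M\otimes_AQ).\]
We use the following standard facts about finitely generated modules \cite[Chs.~2, 3 and \S6.3]{MR}.
\begin{enumerate}[(R1)]
\item Rank is additive, and $\rk M=0$ if and only if $M$ is torsion. The quotient of a module by an essential submodule is torsion. Every essential right ideal contains a regular element.
\item A torsion-free module of rank $r/s$ has uniform dimension $r$.
\item If $M$ is torsion, then $\Kdim M<\Kdim A_A$. So under \eqref{H}, $\Kdim M$ is finite.
\item If $A$ is also left noetherian, then for every finite set $Y\subseteq Q$ there is a regular $b\in A$ with $bY\subseteq A$. Consequently a torsion-free module of rank at most $n$ embeds in $A^n$.
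\end{enumerate}

\subsection{A proposition about pencils of homomorphisms}\label{sec:pencils}

If a matrix $f$ over an infinite field has maximal rank in a pencil $f-cg$, then $g$ maps the kernel of $f$ into its image. This observation is classical; compare \cite{Fl}. We need a version for the length $\ell_d$.

\begin{prp}\label{prp:pencil}
Let $f,g:N\to W$ be homomorphisms of $A$-modules, where $W$ is noetherian and $\Kdim W\le d$. There is a nonzero $p\in\K[u]$, a product of linear factors, such that
\[
\ell_d\big(\coker(f-cg)\big)\le \ell_d\big(W/(f(N)+g(\ker f))\big)
\]
for all $c\in\K$ with $p(c)\ne0$.
\end{prp}
\begin{proof}
Let $u$ be a central variable and put
\[C=\coker\big(f-ug:N[u]\to W[u]\big).\]
By the Hilbert basis theorem for modules, $C$ is a noetherian $A[u]$-module. For $c\in\K$ we have $C/C(u-c)\cong\coker(f-cg)$.

Let $T\subseteq C$ consist of the elements killed by some product of factors $u-c$ with $c\in\K$. This is an $A[u]$-submodule. It is finitely generated, so a single such product $p$ kills it. Put $\bar C=C/T$. Then every $u-c$ acts injectively on $\bar C$. If $p(c)\neq0$, then $T=T(u-c)$, and therefore
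\begin{equation}\label{eq:fibre}
\bar C/\bar C(u-c)\cong\coker(f-cg).
\end{equation}

We claim that $\ell_d(\bar C/\bar C(u-c))$ is the same for all $c\in\K$. Let $C_m$ be the image of $W+Wu+\dots+Wu^m$ in $\bar C$. It is a noetherian $A$-module of dimension at most $d$. Since $C_{m+1}=C_0+C_m(u-c)$, we have
\[
C_{m+1}/C_m(u-c)\cong C_0/\big(C_0\cap C_m(u-c)\big),\qquad
\bar C/\bar C(u-c)\cong C_0/\big(C_0\cap \bar C(u-c)\big).
\]
The submodules $C_0\cap C_m(u-c)$ of $C_0$ form an ascending chain with union $C_0\cap\bar C(u-c)$, and this chain stabilizes. As $C_m(u-c)\cong C_m$, it follows that
\[
\ell_d\big(\bar C/\bar C(u-c)\big)=\ell_d(C_{m+1})-\ell_d(C_m)\qquad\text{for all large $m$.}
\]
Given two values of $c$, we take $m$ large enough for both, and the claim follows.

It remains to look at $c=0$. If $y\in\ker f$, then $g(y)u=-(f-ug)(y)$ is zero in $C$, so the class of $g(y)$ lies in $T$. Hence $\bar C/\bar Cu$ is a quotient of $W/(f(N)+g(\ker f))$. Together with the claim and \eqref{eq:fibre}, this gives the inequality.
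\end{proof}

\section{Surjectivity by perturbation}\label{sec:perturbation}

\subsection{Full right ideals}
Let $\cS$ be a class of noetherian $A$-modules of finite Krull dimension which contains $0$ and is closed under isomorphisms, submodules, quotients and extensions.

\begin{dfn}
A right ideal $I$ is \emph{full} (with respect to $\cS$) if $AK=A$ for every right ideal $K\subseteq I$ with $I/K\in\cS$.
\end{dfn}

Since $\cS$ is closed under extensions, fullness is inherited:
\begin{equation}\label{eq:inherit}
\text{if $I$ is full, $K\subseteq I$ and $I/K\in\cS$, then $K$ is full.}
\end{equation}

\begin{example}\label{ex:simple}
Let $A$ be simple and right noetherian, and assume \eqref{H}. By (R3) we may take for $\cS$ the finitely generated torsion modules. Then every nonzero right ideal $I$ is full. Indeed, if $I/K$ is torsion then $K\neq0$, so the two-sided ideal $AK$ equals $A$.
\end{example}

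\subsection{Independent directions}
Let $\varphi:I\to N$ have kernel $K$. We regard $x\in N$ as independent of $\varphi$ when $xK$ is almost all of $N$. The next lemma shows that the cokernels of all the maps $\varphi+cx$ are then quotients of a single small module, to which Proposition \ref{prp:pencil} applies. The dimension of $N$ itself may be much larger than $d$.

\begin{lem}\label{lem:independent}
Let $I$ be a right ideal, $N$ a noetherian module, $\varphi:I\to N$ a homomorphism with kernel $K$, and $x\in N$. Assume that $N/\varphi(I)$ and $N/xK$ have Krull dimension at most $d$. Then $\Kdim\coker(\varphi+cx)\le d$ for all $c\in\K$, and
\[
\ell_d\big(\coker(\varphi+cx)\big)\le\ell_d\big(N/(\varphi(I)+xK)\big)
\]
for all but finitely many $c\in\K$.
\end{lem}
\begin{proof}
Put
\[W=(N\oplus N)\big/\{(\varphi(a),xa)\mid a\in I\},\]
and define $f,g:N\to W$ by $f(y)=\overline{(0,y)}$ and $g(y)=\overline{(y,0)}$. Then $\ker f=xK$, and the first projection identifies $W/f(N)$ with $N/\varphi(I)$. So there is an exact sequence
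\[0\to N/xK\to W\to N/\varphi(I)\to0,\]
which shows that $\Kdim W\le d$. The same identification gives
\[W/\big(f(N)+g(\ker f)\big)\cong N/(\varphi(I)+xK).\]
The map $N\oplus N\to N$, $(y_1,y_2)\mapsto y_1+cy_2$, is surjective with kernel $\{(-cy,y)\mid y\in N\}$. It therefore induces an isomorphism $\coker(f-cg)\cong\coker(\varphi+cx)$. Now apply Proposition \ref{prp:pencil}.
\end{proof}

We come to the main result of this section.

\begin{thm}\label{thm:key}
Let $I$ be a full right ideal, $N\in\cS$, and $\varphi:I\to N$ a homomorphism. Then $\varphi+x$ is surjective for some $x\in N$.
\end{thm}
\begin{proof}
Fix an integer $n\ge0$. For $-1\le d\le n$ consider the following statement.
\begin{quote}
$(*_d)$\quad For every full right ideal $I$, every $N\in\cS$ with $\Kdim N\le n$, and every $\varphi:I\to N$, there is $x\in N$ with $\Kdim\coker(\varphi+x)\le d$.
\end{quote}
The statement $(*_n)$ is trivial, and we want $(*_{-1})$. So we assume $(*_d)$ for some $d\ge0$ and prove $(*_{d-1})$.

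Let $I,N,\varphi$ be given. By $(*_d)$, some of the maps $\varphi+x$ have a cokernel of dimension at most $d$. Replace $\varphi$ by one of these for which $\ell_d$ of the cokernel is least. This does not change the set $\{\varphi+x\mid x\in N\}$. Put $L=\varphi(I)$ and $K=\ker\varphi$. We must show that $\ell_d(N/L)=0$, so suppose that $\ell_d(N/L)>0$.

First we find a direction which reaches the cokernel. Since $I/K\cong L\in\cS$, we have $AK=A$. Hence $N=NK=\sum_{x\in N}xK$, and finitely many terms of this sum suffice. As $\Kdim N/L=d$, there is $x_0\in N$ such that $(L+x_0K)/L$ has dimension $d$. Thus
\begin{equation}\label{eq:drop}
\ell_d\big(N/(L+x_0K)\big)<\ell_d(N/L).
\end{equation}

Next we make this direction independent of $\varphi$, without changing it modulo $L$. Let
\[K'=\{a\in K\mid x_0a\in L\}.\]
The module $K/K'$ embeds in $N/L$, so $K'$ is full by \eqref{eq:inherit}. Apply $(*_d)$ to the homomorphism $K'\to L$, $a\mapsto x_0a$. We obtain $y\in L$ such that $\Kdim L/(x_0+y)K'\le d$. Put $x=x_0+y$. Both $N/L$ and $L/xK'$ have dimension at most $d$, and $xK'\subseteq xK$. Therefore
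\[\Kdim N/xK\le d.\]
Moreover $L+xK=L+x_0K$, because $y\in L$.

Since $\K$ is infinite, Lemma \ref{lem:independent} and \eqref{eq:drop} now give $c\in\K$ such that $\coker(\varphi+cx)$ has dimension at most $d$ and
\[\ell_d\big(\coker(\varphi+cx)\big)\le\ell_d\big(N/(L+x_0K)\big)<\ell_d(N/L).\]
This contradicts the choice of $\varphi$.
\end{proof}

\subsection{Cyclic modules}
The following criterion does not require $A$ to be simple.

\begin{thm}\label{thm:cyclic}
Let $A$ be a right noetherian algebra over an infinite field, and let $N$ be a finitely generated module of finite Krull dimension. The following are equivalent:
\begin{enumerate}[{\rm (i)}]
\item for every $r\ge1$, every submodule of $N^r$ is cyclic;
\item there is $m$ such that, for every $r\geq1$, every submodule of $N^r$ is generated by $m$ elements;
\item no subquotient of $N$ is isomorphic to a nonzero right ideal of a simple factor ring of $A$.
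\end{enumerate}
\end{thm}
\begin{proof}
(i)$\Rightarrow$(ii): This is trivial.

(ii)$\Rightarrow$(iii): Suppose that a nonzero right ideal $X$ of a simple factor ring $B$ is a subquotient of $N$. Then $X^r$ is a subquotient of $N^r$, so it has $m$ generators. Taking ranks over $B$ gives $r\rk X\le m$ for all $r$, which is impossible.

(iii)$\Rightarrow$(i): Let $\cS$ be the class of all finitely generated modules of finite Krull dimension satisfying (iii). It is closed under submodules and quotients. To check extensions, let $M',M/M'\in\cS$, and suppose that a nonzero right ideal $X$ of a simple factor ring is a subquotient of $M$. There is $X'\subseteq X$ such that $X'$ is a subquotient of $M'$ and $X/X'$ is a subquotient of $M/M'$. The first property forces $X'=0$, and then the second contradicts $M/M'\in\cS$.

The right ideal $A$ is full. Indeed, if $A/K\in\cS$ and $AK$ lay in a maximal two-sided ideal $\mathfrak m$, then $A/\mathfrak m$ would belong to $\cS$. Theorem \ref{thm:key}, with $I=A$ and $\varphi=0$, shows that every module in $\cS$ is cyclic. This includes all submodules of $N^r$.
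\end{proof}

\begin{thm}\label{thm:two}
Let $A$ be a simple right noetherian ring satisfying \eqref{H}. Then every finitely generated torsion right $A$-module is cyclic, and every right ideal of $A$ is generated by two elements.
\end{thm}
\begin{proof}
The first assertion follows from (R3) and Theorem \ref{thm:cyclic}, since a nonzero right ideal is not torsion. Given a right ideal $J$, choose a right ideal $J'$ such that $E=J\oplus J'$ is essential in $A$. Then $E$ contains a regular element $b$. The module $E/bA$ is torsion, hence cyclic. So $E$ has two generators, and so does its quotient $J$.
\end{proof}

\section{Modules over simple noetherian rings}\label{sec:structure}
In this section $A$ is a simple noetherian ring of Goldie rank $s$ satisfying \eqref{H}.

\subsection{Comparison by rank}

\begin{prp}\label{prp:rank}
Let $M$ be a finitely generated module. For every $n$, every submodule $I\subseteq A^n$ with $\rk I>\rk M$, and every $\varphi:I\to M$, there is $\psi:A^n\to M$ such that $\varphi+\psi|_I$ is surjective.
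\end{prp}
\begin{proof}
We first show that the assertion holds for $M$ if it holds for a submodule $M'$ and for $M/M'$. Homomorphisms $A^n\to M/M'$ lift to $M$, so we may assume that $\varphi$ induces a surjection $I\to M/M'$. Its kernel $I'=\varphi^{-1}(M')$ satisfies
\[\rk I'=\rk I-\rk M/M'>\rk M'.\]
Choose $\psi:A^n\to M'$ such that $\varphi+\psi$ maps $I'$ onto $M'$. The induced map $I\to M/M'$ is unchanged, so $\varphi+\psi$ maps $I$ onto $M$.

Pulling back a composition series of $M\otimes_AQ$ gives a finite series of $M$ whose factors are torsion, or torsion-free of rank $1/s$. It suffices to treat these two cases.

Suppose that $M$ is torsion. Choose a uniform submodule $U\subseteq I$. The kernels of the coordinate projections $A^n\to A$ have zero intersection, so one of these projections, say $\pi$, is injective on $U$. Apply Theorem \ref{thm:key} and Example \ref{ex:simple} to the map $\varphi\circ(\pi|_U)^{-1}:\pi(U)\to M$. We obtain $x\in M$ such that $v\mapsto\varphi(v)+x\pi(v)$ maps $U$ onto $M$, as required.

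Now suppose that $M$ is torsion-free of rank $1/s$. By (R2), $I$ contains a direct sum $U\oplus U'$ of two uniform submodules. We may assume that $\varphi(U)\ne0$. Indeed, otherwise choose a coordinate projection $\pi$ with $\pi(U)\neq0$. Simplicity gives $M\pi(U)=M$, so $x\pi(U)\ne0$ for some $x\in M$, and we replace $\varphi$ by $\varphi+x\pi$. It follows that $N=M/\varphi(U)$ is torsion.

The $Q$-module $Q^n$ is semisimple and contains $UQ\oplus U'Q$, where $U'Q$ is simple. Hence some $Q$-linear map $Q^n\to Q$ vanishes on $U$ and is injective on $U'$. This map is left multiplication by a row vector. Clearing denominators on the left by (R4), we get $\pi':A^n\to A$ which vanishes on $U$ and is injective on $U'$. Apply Theorem \ref{thm:key} to the map $\pi'(U')\cong U'\to N$ induced by $\varphi$, and lift the resulting element of $N$ to $x'\in M$. Then $\varphi+x'\pi'$ maps $U$ onto $\varphi(U)$ and induces a surjection $U'\to M/\varphi(U)$. So it is surjective.
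\end{proof}

\begin{thm}\label{thm:comparison}
Let $F,M$ be finitely generated modules with $\rk F>\rk M$. If $\alpha:F\to M$ and $\beta:G\to M$ are homomorphisms with $\alpha(F)+\beta(G)=M$, then $\alpha+\beta\theta$ is surjective for some $\theta:F\to G$. In particular, $M$ is a homomorphic image of $F$.
\end{thm}
\begin{proof}
By (R4) there is a homomorphism $\iota:F\to A^n$ with torsion kernel. Put $L=\beta(G)$ and $F'=\alpha^{-1}(L)$. Since $F/F'\cong M/L$, we have $\rk F'>\rk L$. Let $I\subseteq F'$ be maximal with $I\cap\ker\iota=0$. Then $I\oplus(F'\cap\ker\iota)$ is essential in $F'$, so $\rk I=\rk F'$.

Proposition \ref{prp:rank}, applied to $\iota(I)\cong I$, gives $\psi:A^n\to L$ such that $\alpha+\psi\iota$ maps $I$ onto $L$. This map agrees with $\alpha$ modulo $L$, so it maps $F$ onto $M$. Lift $\psi$ to $\tilde\psi:A^n\to G$ and put $\theta=\tilde\psi\iota$. For the last assertion take $G=M$, $\beta=\mathrm{id}$ and $\alpha=0$.
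\end{proof}

\subsection{Generators, stable range and cancellation}
The deductions below follow the usual pattern, as in \cite{St77} and \cite[Ch.~11]{MR}.

\begin{cor}\label{cor:structure}
Let $M$ be a finitely generated module.
\begin{enumerate}[{\rm (a)}]
\item If $M$ is not free, its least number of generators is exactly $\lfloor\rk M\rfloor+1$.
\item For all $a,b,c\in A$ there are $v,w\in A$ with
\[aA+bA+cA=(a+cv)A+(b+cw)A.\]
In particular, the stable rank of $A$ is at most two.
\item $M\cong A^m\oplus M_0$ for some $m\geq 0$ and some $M_0$ of rank at most one. If $M$ is torsion-free, then $M_0$ is isomorphic to a right ideal.
\item If $\rk M>1$ and $M\oplus P\cong M'\oplus P$ with $P$ finitely generated projective, then $M\cong M'$.
\end{enumerate}
\end{cor}
\begin{proof}
(a) A surjection $A^n\to M$ has nonzero kernel, which has positive rank, so $n>\rk M$. Conversely, for $n>\rk M$ a surjection exists by Theorem \ref{thm:comparison}.

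(b) Apply Theorem \ref{thm:comparison} to the module $aA+bA+cA$, with $F=A^2$, $G=A$, $\alpha=(a,b)$ and $\beta=c$.

(c) If $\rk M>1$, then $M$ maps onto $A$, so $A$ splits off. Repeat this, and then use (R4).

(d) By adding a complement to $P$ and cancelling one summand at a time, we reduce to $P=A$. Then $M'$ is isomorphic to the kernel of a surjection $(\alpha,\beta):M\oplus A\to A$. Choose $\theta:M\to A$ such that $\alpha'=\alpha+\beta\theta$ is surjective, and let $\sigma:A\to M$ be a section of $\alpha'$. Composing on the right with the automorphism $(m,a)\mapsto(m,a+\theta(m))$ turns $(\alpha,\beta)$ into $(\alpha',\beta)$. Composing further with $(m,a)\mapsto(m+\sigma(a-\beta(a)),a)$ turns it into $(\alpha',\mathrm{id})$. The kernel of this map is the graph of $-\alpha'$, which is isomorphic to $M$.
\end{proof}

\begin{rem}
In characteristic zero the first Weyl algebra has a stably free right ideal which is not free \cite[\S11.2]{MR}. So the number two in Theorem \ref{thm:two} cannot be lowered, and the strict inequalities in Theorem \ref{thm:comparison} and in (d) cannot be relaxed.
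\end{rem}

\begin{rem}
In the proof of Theorem \ref{thm:comparison}, $\theta$ factors through any prescribed $\iota$ with torsion kernel. Taking $\iota=\operatorname{diag}(d_1,d_2)$ with $d_1,d_2$ regular, we may require $v\in Ad_1$ and $w\in Ad_2$ in (b). For the Weyl algebras this recovers the strong form of Stafford's theorem \cite{St78}.
\end{rem}

\subsection{Morita equivalence with a domain}

\begin{thm}\label{thm:morita}
The following are equivalent:
\begin{enumerate}[{\rm (i)}]
\item $A$ is Morita equivalent to a domain;
\item $\rk:K_0(A)\to\frac1s\Z$ is surjective;
\item $1\in A$ is a sum of $s$ nonzero orthogonal idempotents.
\end{enumerate}
These conditions hold if $A$ has finite global dimension.
\end{thm}
\begin{proof}
(i)$\Rightarrow$(ii): A noetherian domain is uniform as a module over itself. The corresponding $A$-module is finitely generated, projective and uniform, so its rank is $1/s$.

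(ii)$\Rightarrow$(iii): Choose finitely generated projective modules $P_1,P_2$ with $\rk P_1-\rk P_2=1/s$. By Theorem \ref{thm:comparison} there is a surjection $P_1\to P_2$. Its kernel $P$ is projective of rank $1/s$. By the same theorem, $P$ splits off every finitely generated module of rank greater than $1/s$. Hence $A_A\cong P^{s-1}\oplus P'$ with $\rk P'=1/s$, and this decomposition provides the idempotents.

(iii)$\Rightarrow$(i): Let $e$ be one of the idempotents. Since $Q$ has length $s$, the module $eQ$ is simple. So $eAe$ is a subring of the division ring $eQe$. Since $AeA=A$, the rings $A$ and $eAe$ are Morita equivalent.

Finally, if the global dimension is finite, a uniform right ideal has a finite resolution by finitely generated projective modules. The alternating sum of their classes has rank $1/s$, which proves (ii).
\end{proof}

\section{Relation to differential operators and enveloping algebras}\label{sec:applications}
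In this section $\K$ has characteristic zero. We use the following fact \cite[\S1.6, \S6.5]{MR}. If an algebra has an exhaustive filtration indexed by $\Z_{\geq0}$ whose associated graded algebra is commutative and finitely generated, then it is noetherian and has finite Krull dimension on both sides. If such an algebra is simple, then all results of Sections \ref{sec:perturbation} and \ref{sec:structure} apply to it, for left as well as right modules.

\subsection{Differential operators}

\begin{cor}
Let $X$ be a smooth irreducible affine variety over $\K$. Then every left or right ideal of $\mathcal D(X)$ is generated by two elements, and every finitely generated torsion $\mathcal D(X)$-module is cyclic. Every finitely generated stably free $\mathcal D(X)$-module of rank at least two is free.
\end{cor}
\begin{proof}
The ring $\mathcal D(X)$ is a simple domain, and its associated graded algebra for the order filtration is $\mathcal O(T^*X)$ \cite[Ch.~15]{MR}. Apply Theorem \ref{thm:two} and Corollary \ref{cor:structure}(d).
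\end{proof}

\subsection{Simple quotients of enveloping algebras}

\begin{cor}
Let $\mathfrak g$ be a finite-dimensional Lie algebra over $\K$ and $J$ a maximal two-sided ideal of $U(\mathfrak g)$. Then every left or right ideal of $U(\mathfrak g)/J$ is generated by two elements, and $U(\mathfrak g)/J$ has stable rank at most two. If its global dimension is finite, it is Morita equivalent to a domain.
\end{cor}
\begin{proof}
The associated graded algebra for the standard filtration is a quotient of $S(\mathfrak g)$. Apply Theorem \ref{thm:two}, Corollary \ref{cor:structure}(b) and Theorem \ref{thm:morita}.
\end{proof}

\subsection{Twisted generalized Weyl algebras}\label{sec:tgw}
Let $\K$ be algebraically closed. Let $\Gamma$ be a finite multiquiver with vertex set $V$, edge set $E$ and incidence matrix $\gamma:\Z V\to\Z E$, and let $\mathcal A(\Gamma)$ be the twisted generalized Weyl algebra defined in \cite{HS}. If $\gamma$ is injective and the underlying undirected graph is acyclic, then \cite[Thms.~4.11 and 4.18]{HS} identify $\mathcal A(\Gamma)$ with the subalgebra
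\begin{equation}\label{eq:veronese}
\bigoplus_{g\in\gamma(\Z V)}A_E(\K)_g
\end{equation}
of the $\Z E$-graded Weyl algebra $A_E(\K)$.

\begin{cor}
Assume that the underlying undirected graph of $\Gamma$ is acyclic and that $\gamma$ is square with nonzero determinant. Then $\mathcal A(\Gamma)$ is a simple noetherian ring satisfying \eqref{H}. In particular, all its one-sided ideals are generated by two elements.
\end{cor}
\begin{proof}
The algebra \eqref{eq:veronese} is the fixed ring of the finite group $\Hom(\Z E/\gamma(\Z V),\K^\times)$, acting through the grading. The units of $A_E(\K)$ are scalars, so this action is outer. The fixed ring of a finite outer action on a simple ring of characteristic zero is simple \cite[Ch.~2]{Mo}. For the Bernstein filtration, the associated graded algebra of the fixed ring is a ring of polynomial invariants of a finite group, hence finitely generated.
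\end{proof}

\begin{example}
The multiquiver $\widetilde{C_n}$ of \cite{HS} is acyclic and has $\det\gamma=2$. The corollary therefore covers the quotient of $U(\mathfrak{sp}_{2n})$, $n\ge2$, by the annihilator of an infinite-dimensional simple completely pointed module, which is shown in \cite{HS} to be $\mathcal A(\widetilde{C_n})$.
\end{example}

\end{document}
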